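\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb,enumerate}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\WA}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\eu}{\mathrm{eu}}

\begin{document}

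\title[A $(g+1)^n$ theorem]{A $(g+1)^n$ theorem for complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W$ be an irreducible complex reflection group with rank $n$ and $N$ reflections, and let $g=2N/n$. Griffeth proved that the diagonal coinvariant ring of $W$ has dimension at least $(g+1)^n$. This inequality is often strict. We enlarge the ideal of invariants by explicit relations, defined by one elementary condition for each reflecting hyperplane, and prove that the resulting ring has dimension exactly $(g+1)^n$. We also resolve this ring by a complex of differential forms. For symmetric groups the new relations are redundant, so the theorem extends Haiman's $(n+1)^{n-1}$ theorem to all complex reflection groups. The proof uses neither the classification nor Hecke algebras.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Diagonal coinvariant rings} Let $W\subseteq \mathrm{GL}(\hh)$ be an irreducible complex reflection group of rank $n$, let $N$ be the number of its reflections, and put $g=2N/n$. We write $V=\hh\oplus\hh^*$ and
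$$S=\CC[V]=\CC[x_1,\dots,x_n,y_1,\dots,y_n],$$
where $x_i\in\hh^*$ and $y_i\in\hh$ are dual bases. The \emph{Euler grading} places the $x_i$ in degree $1$ and the $y_i$ in degree $-1$. The diagonal coinvariant ring is $R_W=S/I_W$, where $I_W$ is generated by the invariants without constant term.

Haiman \cite{Hai2} proved that $\dim R_{S_n}=(n+1)^{n-1}$. The expected analog for other groups is $(g+1)^n$, and this is a lower bound by theorems of Gordon \cite{Gor} for real groups and Griffeth \cite{Gri1} in general. But equality already fails for $B_4$ and $D_4$ \cite{Hai1}, and for every $B_n$ with $n\geq 4$ \cite{AjGr}. The known quotients of dimension $(g+1)^n$ are obtained by filtering representations of Cherednik algebras, a construction which does not supply defining relations. Our purpose is to write down, uniformly in $W$, relations which give an exact dimension formula.

\subsection{The missing relations} Let $\Omega^q$ be the $S$-module of polynomial $q$-forms on $V$, and let $\iota$ be contraction with the radial vector field, so that $\iota(dx_i)=x_i$ and $\iota(dy_i)=y_i$. By Euler's identity,
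$$I_W=\iota\big(S\cdot(\Omega^1)^W\big).$$
For a reflecting hyperplane $H$, let $W_H$ be its pointwise stabilizer, a cyclic group of order $n_H$. We impose invariance one hyperplane at a time:
$$\Omega^q_W=\bigcap_H S\cdot(\Omega^q)^{W_H}\qquad\text{and}\qquad J_W=\iota(\Omega^1_W)\supseteq I_W.$$
To make this concrete, choose linear coordinates on $V$ consisting of an equation $x_H\in\hh^*$ of $H$, a root $y_H\in\hh$ of $W_H$, and $2n-2$ coordinates fixed by $W_H$. A one-form lies in $\Omega^1_W$ exactly when, for each $H$,
\begin{equation}\label{concrete}
\text{its $dx_H$-coefficient lies in $(x_H^{n_H-1},y_H)$ and its $dy_H$-coefficient in $(x_H,y_H^{n_H-1})$.}
\end{equation}

\begin{theorem}\label{main}
For every irreducible complex reflection group $W$,
$$\dim S/J_W=(g+1)^n.$$
The Hilbert series of $S/J_W$ for the Euler grading is $t^{-N}(1+t+\cdots+t^g)^n$.
\end{theorem}

We obtain this from a resolution.

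\begin{theorem}\label{main2}
The following complex is exact:
$$0\to\Omega_W^{2n}\xrightarrow{\iota}\cdots\xrightarrow{\iota}\Omega^2_W\xrightarrow{\iota}\Omega^1_W\xrightarrow{\iota} S\to S/J_W\to0.$$
\end{theorem}

The two theorems give an exact expression for the error in Griffeth's bound.

\begin{corollary}\label{excess}
We have
$$\dim R_W=(g+1)^n+\dim\frac{\Omega^1_W}{S\cdot(\Omega^1)^W+\iota(\Omega^2_W)}.$$
\end{corollary}

For symmetric groups the last term vanishes by a short interpolation argument (see \ref{Sn}), and we recover Haiman's theorem. We do not evaluate this term in general. Nor do we prove that $S/J_W$ is the same quotient of $R_W$ as the one constructed in \cite{Gri1}, although we expect this. Our proof is independent of that construction.

\subsection{Earlier work} The closest result is due to Boixeda Alvarez and Losev \cite[Theorem 1.2]{BoLo}. For a Weyl group with Coxeter number $h=g$, they show that a certain fiber of a bimodule built from the Procesi sheaf has dimension $(h+1)^n$. In a different language, this is the crystallographic case of our dimension formula, and we use the same kind of bimodule. Their upper bound comes from affine Springer fibers, which are not available for non-crystallographic or non-real groups. When all $n_H=2$, the symplectic form identifies $\Omega^1_W$ with the vector fields tangent to the subspaces $V^H=\{x_H=y_H=0\}$. Thus $S/J_W$ is a symplectic analog of the Solomon--Terao algebra of \cite{AMMN}.

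\subsection{The method} The proof rests on two vanishing theorems. The first, in Section \ref{rotation section}, concerns the Koszul homology of semistable $S\rtimes W$-modules. It uses the quaternionic rotation of Cherednik algebra modules by which Griffeth \cite{Gri2} recently reproved the $n!$ theorem (see also \cite{Sar} for such metrics), together with a finite-dimensional version of an argument of Verbitsky \cite{Ver}. This is a way in which Cherednik algebras yield upper bounds, as was hoped for in \cite{Gri2}.

The second, in Section \ref{square section}, concerns the tensor square of the universal family on the moduli space of these modules. It uses quantization in positive characteristic, following Bezrukavnikov--Kaledin \cite{BeKa}, Losev \cite{Los} and \cite{BoLo}. Those papers treat the endomorphism sheaf and its twists by line bundles. When $W$ has reflections of order greater than $2$ the tensor square is not of this form, and we reach it through a bimodule between the quantization and its opposite.

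\section{Constellations and quaternionic rotation}\label{rotation section}

\subsection{Stability} The letter $s$ will run over the reflections of $W$ in this section. For a finite-dimensional $W$-module $M$ put $\theta(M)=-\sum_s\tr(s,M)$, an integer. A finite-dimensional $S\rtimes W$-module $M$ is \emph{semistable} if $\theta(M)=0$ and $\theta(M')\geq0$ for all submodules $M'$. It is \emph{stable} if moreover the inequality is strict for $0\neq M'\neq M$. A \emph{constellation} is an $S\rtimes W$-module affording the regular representation of $W$.

The algebra $S\rtimes W$ is Morita equivalent to a quotient of the path algebra of the McKay quiver, so the results of King \cite{Kin} apply. In particular there is a moduli space of semistable constellations, projective over the moduli space of semisimple ones.

\subsection{Rotation} Take the $x_i$ orthonormal for a $W$-invariant Hermitian form. Let $e_1,\dots,e_{2n}$ be the basis of $V$ dual to $x_1,\dots,x_n,y_1,\dots,y_n$, and declare it orthonormal. The antilinear map $j$ with $je_i=e_{n+i}$ and $je_{n+i}=-e_i$ commutes with $W$. Put $\omega=\sum_i e_i\wedge e_{n+i}$, and let $\lambda$ be the adjoint of multiplication by $\omega$ on $\Lambda^\bullet V$. For a reflection $s$ put $\omega_s=e\wedge je$, where $e$ is a unit vector in $(1-s)\hh$. Then
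\begin{equation}\label{omegas}
\omega_s^2=0,\qquad \omega_s\wedge s\alpha=\omega_s\wedge\alpha\ \ \text{for }\alpha\in\Lambda^\bullet V,\qquad \sum_s\omega_s=\frac Nn\,\omega,
\end{equation}
the last by Schur's lemma.

Let $M$ be a finite-dimensional unitary $W$-module. We work in the algebra $\End(M)\otimes\Lambda^\bullet V$, to which we extend $j$ by $j(a\otimes\alpha)=a^*\otimes j\alpha$. For $A,B$ of degree one write $[A,B]=AB+BA$, and note that $j(AB)=-(jB)(jA)$ and $j^2A=-A$. An equivariant action of the coordinates on $M$ is a $W$-invariant element $A=\sum A_a\otimes e_a$. It makes $M$ an $S\rtimes W$-module when $A^2=0$. It makes $M$ a module for the rational Cherednik algebra $H_\kappa$ at $t=0$ when $A^2=\kappa$, where
$$\kappa=-\sum_s s\otimes\omega_s.$$
Put $\mu(A)=\lambda[A,jA]=\sum_a[A_a,A_a^*]$. By \cite{Kin}, an $S\rtimes W$-module is a direct sum of stable modules if and only if it has a $W$-invariant metric with $\mu(A)=\lambda\kappa$. Likewise an $H_\kappa$-module is semisimple if and only if it has one with $\mu=0$.

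\begin{lemma}\label{rotation}
Suppose $M$ is a multiple of the regular representation. Then $A\mapsto A+jA$ is a bijection
$$\{A\mid A^2=0,\ \mu(A)=\lambda\kappa\}\longrightarrow\{C\mid C^2=\kappa,\ \mu(C)=0\},$$
and $[A,jA]=\kappa$ for every $A$ in the first set.
\end{lemma}

\begin{proof}
For $C$ of degree one, cyclicity of the trace gives $\tr(C^4)=0$. Polarizing,
\begin{equation}\label{CW}
\tr([A,B]^2)=-2\,\tr(A^2B^2).
\end{equation}
For $\alpha$ of degree two, expansion in the basis gives
$$\langle\tr(\alpha\cdot j\alpha),\omega^2/2\rangle=|\lambda\alpha|^2-|\alpha|^2.$$
Hence $\alpha=0$ whenever $j\alpha=\alpha$, $\lambda\alpha=0$ and $\tr(\alpha^2)=0$. Also $\tr(\kappa^2)=0$, since $\tr(ss')=0$ unless $s'=s^{-1}$, and then $\omega_s\omega_{s'}=0$.

Let $A$ lie in the first set and put $B=jA$, so $B^2=0$. The operators attached by $A$ and $B$ to a coordinate fixed by $s$ commute with $s$. It follows that $\tr(s[A,B])\in\CC\omega_s$, and so $\tr([A,B]\kappa)=0$. By \eqref{CW} the criterion above applies to $\alpha=[A,B]-\kappa$, and $[A,B]=\kappa$. Thus $C=A+B$ has $C^2=\kappa$ and $[C,jC]=[A+B,B-A]=0$.

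Conversely let $C$ lie in the second set. Then $(jC)^2=-\kappa$, so $\tr([C,jC]^2)=0$ by \eqref{CW}, and $[C,jC]=0$. Therefore $A=(C-jC)/2$ satisfies $A^2=0$, $[A,jA]=\kappa$ and $A+jA=C$.
\end{proof}

\subsection{K\"ahler identities} Let $(M,A)$ and $(M',A')$ be $S\rtimes W$-modules with $W$-invariant metrics. On $(\Hom(M',M)\otimes\Lambda^qV)^W$ put $df=Af-(-1)^qfA'$, and define $d_j$ in the same way from $jA$ and $jA'$. Write $\{\ ,\ \}$ for the anticommutator, $\Delta=\{d,d^*\}$ and $\Delta_j=\{d_j,d_j^*\}$.

The commutator of $\lambda$ with multiplication by $e_a$ is the adjoint of multiplication by $je_a$. Hence $[\lambda,d]=d_j^*$ and $[\lambda,d_j]=-d^*$. As $d^2=d_j^2=0$, we obtain
\begin{equation}\label{Kahler}
\{d,d_j^*\}=0\qquad\text{and}\qquad \Delta_j-\Delta=[\lambda,\{d,d_j\}],
\end{equation}
where $\{d,d_j\}f=[A,jA]f-f[A',jA']$.

\begin{theorem}\label{vanishing}
Let $F$ be a semistable $S\rtimes W$-module affording a multiple of the regular representation. The Koszul complex $(F\otimes\Lambda^\bullet V^*)^W$ has no homology in degrees greater than $n$.
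\end{theorem}

\begin{proof}
We may replace $F$ by the sum of its stable composition factors, and so assume $[A,jA]=\kappa$. Take $M=F$, and let $M'$ be the trivial representation with $A'=0$. For invariant $f$ we have $(s\otimes1)f=(1\otimes s^{-1})f$, so \eqref{omegas} gives $\{d,d_j\}f=\kappa f=-(N/n)\omega f$. Since $[\lambda,\omega]=n-q$ on $\Lambda^qV$, equation \eqref{Kahler} reads
$$\Delta=\Delta_j+\frac Nn(n-q).$$
Thus $H^q(d)=0$ for $q<n$. Finally $\Lambda^qV\cong\Lambda^{2n-q}V^*$ identifies $H^q(d)$ with the Koszul homology in degree $2n-q$.
\end{proof}

\subsection{The moduli space} Let $U$ be the moduli space of stable constellations. Let $\overline X$ be its closure in the semistable moduli space, let $X$ be the normalization of $\overline X$, and put $Y=V/W$.

\begin{lemma}\label{moduli}
The variety $U$ is smooth and irreducible of dimension $2n$, and $X\setminus U$ has codimension at least $4$. There is a crepant projective birational morphism $\pi:X\to Y$, and $\dim\pi^{-1}(0)\leq n$. The variety $X$ is Cohen--Macaulay and $H^{>0}(X,\OO_X)=0$.
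\end{lemma}

\begin{proof}
We recall from \cite{EtGi} that $H_\kappa$ is finite over its central subalgebra $\CC[\hh]^W\otimes\CC[\hh^*]^W$. Its simple modules of dimension $|W|$ afford the regular representation, and are parametrized by the Azumaya locus $Z$ of its center, which is smooth and irreducible of dimension $2n$. Let $\overline Z$ be the closure of $Z$ in the affine moduli space of semisimple $H_\kappa$-modules affording the regular representation.

By the Kempf--Ness theorem (see \cite{Kin,Hos}), the quotients of the two sets in Lemma \ref{rotation} by the unitary automorphism group of $\CC W$ are homeomorphic to the two moduli spaces. On both sides, the stable or simple points are those whose stabilizer consists of scalars. So there is a homeomorphism of pairs $(\overline X,U)\cong(\overline Z,Z)$.

Let $(F,A)$ be stable with $[A,jA]=\kappa$, and take $M=M'=F$ in \eqref{Kahler}. By \eqref{omegas}, $\kappa$ commutes with every invariant $f$. Hence $\Delta=\Delta_j$, and $d+d_j$ is a differential with Laplacian $2\Delta$. The tangent spaces to $U$ at $A$ and to $Z$ at $A+jA$ are $H^1(d)$ and $H^1(d+d_j)$, so both have dimension $2n$. Thus $U$ is smooth and irreducible.

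The form $\sigma(\alpha,\beta)=\lambda\,\tr(\alpha\beta)$ on $H^1(d)$ defines a regular two-form on $U$. It is non-degenerate, because $j$ preserves $\ker\Delta=\ker\Delta_j$ and $\sigma(\alpha,j\alpha)=|\alpha|^2$.

Next let $M$ be a finite-dimensional $H_\kappa$-module, and let $M_b\neq0$ be a generalized eigenspace of the $x$'s, for $b\in\hh$. If $b$ has trivial stabilizer then $\dim M\geq|W|$. Suppose its stabilizer is $W_H$. Compressing the relation for $[x_H,y_H]$ to $M_b$ and taking traces gives $\sum_{s\in W_H\setminus\{1\}}\tr(s,M_b)=0$. So $n_H$ divides $\dim M_b$, and again $\dim M\geq|W|$. The same holds for the $y$'s. Therefore the quasi-finite map $\overline Z\to\hh/W\times\hh^*/W$ sends $\overline Z\setminus Z$ into a product of two subsets of codimension at least $2$. This proves the assertion about $X\setminus U$.

The coordinate rings of free orbits form a dense open subset of $U$. On them the traces of the elements of $S\rtimes W$ span $S^W$. Traces generate the functions on the moduli space of semisimple modules, so we get a projective birational morphism $\pi$. Over the free locus $\sigma$ is a constant multiple of the symplectic form of $V$. Since $\sigma^n$ has no zeros on $U$, the morphism $\pi$ is crepant. So $X$, like $Y$, has canonical and hence rational singularities, which gives the last sentence of the lemma.

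Finally, an affine variety of dimension $2n$ has no homology above degree $2n$ \cite{Ham}. A projective subvariety of $\overline X$ of dimension $k$ has a non-zero class in $H_{2k}(\overline X)=H_{2k}(\overline Z)$, so $k\leq n$.
\end{proof}

\subsection{The structure in codimension one}\label{codim one} The trivial representation occurs once in $\CC W$. So $U$ carries a universal family $\PP$, which we normalize by $\PP^W=\OO_U$.

Fix $H$ and write $\ell=n_H$, $x=x_H$, $y=y_H$. The map $V/W_H\to Y$ is \'etale at the general points of $V^H$, and constellations supported on the orbit of such a point are induced from $W_H$. For a non-trivial character $\chi$ of $W_H$ we have
\begin{equation}\label{induced}
\theta(\mathrm{Ind}_{W_H}^W\chi)=|W|/\ell>0.
\end{equation}
So these constellations are semistable exactly when they are generated by their invariant vector, and then they are stable. Thus, \'etale locally along $V^H$, the variety $X$ is the product of $V^H$ with the $W_H$-Hilbert scheme of $\CC^2$, that is, with the minimal resolution of $\CC^2/W_H$.

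We use the following standard facts on this toric surface. Its exceptional curves are $C_1,\dots,C_{\ell-1}$, and the generic point of $C_i$ lies in the chart $\mathrm{Spec}\,\CC[(x^i/y^{\ell-i})^{\pm1},xy]$, where $C_i$ has equation $xy=0$. The universal family is the sum of line bundles $\NN_k$, indexed by $k$ modulo $\ell$. For $0\leq k\leq\ell$ the bundle $\NN_k$ is generated by $x^k$ and $y^{\ell-k}$, and has degree $\delta_{ik}$ on $C_i$. Along $C_i$ it is generically generated by $x^k$ if $k\leq i$, and by $y^{\ell-k}$ if $k\geq i$. The sections of $\NN_k\otimes\NN_{k'}$ are spanned by products of sections.

The curves $C_i$ give exceptional divisors $D_{H,i}$ of $\pi$, with $H$ taken up to conjugacy. There are no others. Indeed, crepant divisors over $V/W$ correspond to conjugacy classes of age one \cite{ItRe}, which here are the classes of reflections, and these are equal in number to the $D_{H,i}$. For a $W$-module $E$ put
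$$S_E=\bigcap_H S\cdot(S\otimes E)^{W_H}\subseteq S\otimes E.$$
Sections of a vector bundle may be computed in codimension one, so the facts above give
\begin{equation}\label{sections}
\Gamma\big(U,\PP\otimes(\PP\otimes E)^W\big)=S_E.
\end{equation}
In particular $E=\Lambda^qV^*$ gives $\Omega^q_W$.

The $\QQ$-divisor
$$\Theta=-\sum_{H,i}\frac{i(n_H-i)}{n_H}D_{H,i}$$
is $\QQ$-Cartier and ample. To see this, note that the class group of $Y$ is finite, so a rational divisor class on $X$ is determined by its degrees on the curves $C_i$. For $\Theta$ these are $2/n_H$. For King's ample class $\sum_E\theta(E)c_1(\Hom_W(E,\PP))$, summed over irreducible $E$, they are $|W|/n_H$ by \eqref{induced}.

\subsection{Determinantal charts}\label{charts} Semi-invariants of quivers are spanned by determinants \cite{ScVdB}. So for each semistable constellation $F$ there are idempotents $\epsilon_a,\epsilon_b'\in\CC W$, an integer $k>0$, and a matrix $\varphi$ over $S\rtimes W$ defining maps
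$$\varphi_M:\bigoplus_a\epsilon_aM\to\bigoplus_b\epsilon_b'M,$$
such that $\varphi_F$ is bijective and, for all finite-dimensional $M$, the dimension of the target minus that of the source is $k\theta(M)$. Any such $M$ with $\varphi_M$ bijective is semistable, since $\varphi$ is injective on its submodules. The open sets $X_\varphi$ where $\det\varphi\neq0$ cover $X$, and we fix a finite subcover.

\begin{lemma}\label{jets}
Let $\xi\in U\cap X_\varphi$ be a closed point with maximal ideal $\mathfrak m$. Then $S\rtimes W$ and the entries of $\varphi^{-1}$ generate the $\CC$-algebra $\mathcal{E}nd(\PP)/\mathfrak m^2\mathcal{E}nd(\PP)$.
\end{lemma}

\begin{proof}
A subspace of the fiber $F=\PP/\mathfrak m\PP$ preserved by these operators is a submodule with $\theta=0$, so it is $0$ or $F$. By the theorems of Burnside and Wedderburn, in a suitable basis they generate the full matrix algebra over a subalgebra of $\OO_\xi/\mathfrak m^2$. If this subalgebra were proper, a non-zero tangent vector to $U$ would give a trivial deformation of $F$, which is impossible.
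\end{proof}

\section{The tensor square of the universal family}\label{square section}

\subsection{Outline} Let $\BB$ and $\mathcal E$ be the reflexive extensions to $X$ of $\PP\otimes\PP$ and $\mathcal{E}nd(\PP)$. The object of this section is the following theorem. The statement about $\mathcal E$ is a version of a result of Losev \cite{Los}.

\begin{theorem}\label{square}
The sheaves $\BB$ and $\mathcal E$ are maximal Cohen--Macaulay and have no higher cohomology.
\end{theorem}

The idea is that in characteristic $p$ these sheaves are assembled from summands of deformations of the Frobenius pushforwards of $\OO((p-1)\Theta)$ and $\OO$.

\subsection{Reduction modulo $p$}\label{reduction} Fix a positive multiple $m$ of $|W|$ with $m\Theta$ Cartier. Spread out $X$, $U$, $\PP$, $\BB$, $\mathcal E$, the local descriptions of \ref{codim one} and the charts $X_\varphi$ over a finitely generated subring of $\CC$. After localizing this ring, we may assume the following for all geometric fibers. The conclusions of Lemma \ref{moduli} hold. The sheaves $\BB$ and $\mathcal E$ are reflexive, and their cohomology commutes with base change. The conclusion of Lemma \ref{jets} holds, since it asserts the surjectivity of a map of coherent sheaves onto the first jets of $\mathcal{E}nd(\PP)$. Finally, by Serre vanishing there is a single $k_0$ such that $\OO(km\Theta)$ has no higher cohomology for $k\geq k_0$.

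The closed points of the base of large characteristic $p\equiv1 \pmod m$ are Zariski dense, and the Cohen--Macaulay property of fibers is constructible. So it suffices to prove Theorem \ref{square} over the algebraic closure $\FF$ of the residue field of such a point. For the rest of this section we work over $\FF$.

Let $X'=(X,\OO_X^p)$ and $Y'=(Y,\OO_Y^p)$ be the Frobenius twists, and put $\mathcal X=X'\times\mathrm{Spec}\,\FF[\hbar]$. Coherent sheaves on $X$ will also be regarded as coherent sheaves on $X'$. Let $\WA$ be the Weyl algebra over $\FF[\hbar]$, with $[y_i,x_k]=\hbar\delta_{ik}$. It is bigraded with $\hbar$ in bidegree $(1,1)$, and $\WA/\hbar=S$. It is free of rank $p^{2n}$ over its center $S^p[\hbar]$, and Azumaya where $\hbar\neq0$.

We will define reflexive sheaves on $\mathcal X$ by giving their stalks in codimension one. To control them elsewhere we use a standard lemma.

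\begin{lemma}\label{depth}
Let $\cG$ be reflexive on $\mathcal X$. Suppose $\cG/\hbar$ embeds in a maximal Cohen--Macaulay sheaf $\cF$ on $X'$, with cokernel supported in codimension at least $3$. Then $\cG/\hbar=\cF$.
\end{lemma}

\begin{proof}
Otherwise localize at a generic point $\mathfrak m$ of the support of the cokernel. Then $H^2_{\mathfrak m}(\cG/\hbar)=H^2_{\mathfrak m}(\cF)=0$, so $\hbar$ acts surjectively on $H^2_{\mathfrak m}(\cG)$. Since $\cG$ is reflexive, this module is finitely generated by Grothendieck's finiteness theorem \cite[Exp.~VIII]{SGA}, so it is zero. Hence $\cG/\hbar$ has depth at least $2$, which forces it to equal $\cF$.
\end{proof}

\subsection{The quantization} We define reflexive sheaves $\DD$ and $\cQ$ on $\mathcal X$. Away from the exceptional divisors they are the pullbacks of $\WA^W$ and $\WA$. At $D_{H,i}$ we pass to the \'etale neighborhood $V/W_H$, where $\WA^W$ becomes $\WA^{W_H}$ and $\WA$ becomes a sum of copies of $\WA$. The formulas below are preserved by the normalizer of $W_H$, so they descend. We suppress the Weyl algebra of $V^H$, which is a tensor factor throughout.

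Write $\ell=n_H$, $x=x_H$, $y=y_H$ with $[y,x]=\hbar$, and put
$$w=xy,\qquad t=y^{-(\ell-i)}x^i=x^\ell\prod_{r=i+1}^\ell(w+r\hbar)^{-1}.$$
Then $[w,t]=\ell\hbar t$. Using $\prod_{k=0}^{p-1}(w-k\hbar)=x^py^p$, we find $t^p=x^{ip}/y^{(\ell-i)p}$. Therefore
$$\DD_i=\FF[\hbar]\langle t^{\pm1},w\rangle$$
is free of rank $p^{2n}$ over the coordinate ring $\FF[t^{\pm p},x^py^p,\hbar]$ of the chart of $\mathcal X$ at $C_i$. It is Azumaya where $\hbar\neq0$, and $\DD_i/\hbar$ is the coordinate ring of the corresponding chart of $X$. It contains $\WA^{W_H}$, and agrees with it after inverting $x^py^p$. We take $\DD_i$ for the stalk of $\DD$. For the stalk of $\cQ$ we take
$$\WA\cdot\DD_i=\bigoplus_{0\leq k\leq i}x^k\DD_i\ \oplus\bigoplus_{0<k<\ell-i}y^k\DD_i.$$
The equality holds because $x^{-k}y^{\ell-k}\in\FF[w,\hbar]t^{-1}$ for $k\leq i$, while $y^{-(\ell-k)}x^k\in\FF[w,\hbar]t$ for $k\geq i$. Thus $\DD$ is a sheaf of algebras, and $\cQ$ is an $(\WA\rtimes W,\DD)$-bimodule with $\cQ^W=\DD$.

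\begin{lemma}\label{quantization}
We have $\cQ/\hbar=\PP$ on $U$, and $\DD/\hbar=\OO_X$.
\end{lemma}

\begin{proof}
The sheaf $\cQ/\hbar$ is torsion-free, and agrees with $\PP$ in codimension one by the formulas above. So on $U$ it is a subsheaf of $\PP$ containing $1$. Let $\xi\in U\cap X_\varphi$ be a closed point. The determinant of $\varphi$ acting on $\cQ$ vanishes on a divisor, which is Cartier near $(\xi,0)$. Over $X_\varphi$ this divisor contains no point of codimension at most one in $\{\hbar=0\}$. So it misses $(\xi,0)$, and by reflexivity $\varphi$ is invertible on $\cQ$ there.

It follows that $(\cQ/\hbar)_\xi$ is preserved by $\OO^p_\xi$, by $S\rtimes W$ and by the entries of $\varphi^{-1}$. A subalgebra of a finite-dimensional algebra which surjects modulo the square of the radical is the whole algebra. So by Lemma \ref{jets} and Nakayama's lemma over $\OO^p_\xi$, these operators generate $\mathcal{E}nd(\PP)_\xi$. Hence $\cQ/\hbar=\PP$ on $U$. Take invariants and apply Lemma \ref{depth}.
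\end{proof}

\subsection{A bimodule between the quantization and its opposite} Let $\widetilde\DD$ be the image of $\DD$ under the anti-automorphism of $\WA$ that fixes the $x$'s and $y$'s and negates $\hbar$. Then $\widetilde\DD/\hbar=\OO_X$. The stalk $\widetilde\DD_i$ at $D_{H,i}$ is generated by $w$ and $\tilde t^{\pm1}$, where
$$\tilde t=x^iy^{-(\ell-i)}=x^\ell\prod_{r=1}^{\ell-i}(w+r\hbar)^{-1}.$$
Put $\nu(k)=\min(i,\ell-i,k,\ell-k)$ for $0\leq k\leq\ell$, and extend $\nu$ with period $\ell$. Define
$$f=\prod_{k=0}^{p-1}(w-k\hbar)^{\nu(k)}.$$
Since $p\equiv1\pmod\ell$, the degree of $f$ is $(p-1)i(\ell-i)/\ell$.

We claim that $tf=f\tilde t$, or equivalently
$$\frac{f(w+\ell\hbar)}{f(w)}=\frac{\prod_{r=1}^{\ell-i}(w+r\hbar)}{\prod_{r=i+1}^{\ell}(w+r\hbar)}.$$
On the left, the factors $w-k\hbar$ with $0\leq k<p-\ell$ cancel. For $1\leq r\leq\ell$ the factor $w+r\hbar$ has exponent $\nu(\ell-r)-\nu(p-r)=\nu(r)-\nu(r-1)$. This is $1$ for $r\leq\min(i,\ell-i)$, is $-1$ for $r>\max(i,\ell-i)$, and is $0$ otherwise, as on the right.

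So there is a reflexive $(\DD,\widetilde\DD)$-bimodule $\MM$ equal to $\WA^W$ away from the exceptional divisors, with stalk $\DD_if=f\widetilde\DD_i$ at $D_{H,i}$.

\begin{lemma}\label{bimodule}
We have $\MM/\hbar=\OO_X((p-1)\Theta)$.
\end{lemma}

\begin{proof}
The torsion-free $\OO_X$-module $I=\MM/\hbar$ agrees with this line bundle in codimension one, by the formula for $\deg f$. By Lemma \ref{depth} it suffices to show that $I$ is free at each point $\xi$ of codimension two. Such a point lies in $U$. Localize at $(\xi,0)$, where $\mathcal X$ is regular of dimension $3$.

Here $I$ has projective dimension at most one over $\OO_X$, and hence so does $\MM$ over $\DD$. With $T=\Ext^1_\DD(\MM,\MM)$ we get an exact sequence
$$\End_\DD(\MM)\to\End(I)=\OO_X\to T\xrightarrow{\ \hbar\ }T\to\Ext^1_{\OO_X}(I,I)\to0.$$
The first map is onto, because $\widetilde\DD$ acts on $\MM$. So $\hbar$ is injective on $T$.

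On the other hand, $\DD$ is free over $\OO_{\mathcal X}$. After inverting $\hbar$ it is Azumaya in codimension one, hence Azumaya. The ring $\OO_{\mathcal X}[\hbar^{-1}]$ is regular of dimension two, so the reflexive module $\MM[\hbar^{-1}]$ is projective over it, and therefore over $\DD[\hbar^{-1}]$. Thus $T$ is killed by a power of $\hbar$, so $T=0$ and $\Ext^1(I,I)=0$. By Nakayama's lemma, a minimal free resolution of $I$ cannot then have length one.
\end{proof}

\subsection{Proof of Theorem \ref{square}} The sheaves $\DD$ and $\MM$ are equivariant for the total grading, which contracts $Y'\times\mathrm{Spec}\,\FF[\hbar]$ to a point. Modulo $\hbar$ they are maximal Cohen--Macaulay without higher cohomology, by Lemmas \ref{quantization} and \ref{bimodule} and the choice of $p$. By openness of the Cohen--Macaulay locus and the graded Nakayama lemma, the same holds for $\DD$ and $\MM$ themselves, and so for their restrictions to $\hbar=1$. We set $\hbar=1$, change base to the completion of $Y'$ at the origin, and identify these restrictions.

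The fiber of the Azumaya algebra $\WA$ at the origin is $\End(\Sigma)$, where $\Sigma=\FF[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p)$. Lift the projection onto $1\in\Sigma$ to a $W$-invariant idempotent. This identifies the completion of $\WA$ equivariantly with $\End(\mathcal S)$, where $\mathcal S\cong\widehat{S^p}\otimes\Sigma$. Let $\VV$ be the reflexive sheaf generated in codimension one by $\mathcal S^W$. Let $\widetilde\VV$ be the dual of the one generated by $(\mathcal S^*)^W$. Writing $\PP'$ for the Frobenius twist of $\PP$, we have over $U$
$$\VV=(\PP'\otimes\Sigma)^W\qquad\text{and}\qquad\widetilde\VV^*=(\PP'\otimes\Sigma^*)^W.$$
We claim that
\begin{equation}\label{splitting}
\DD=\mathcal{E}nd(\VV)\qquad\text{and}\qquad\MM=\mathcal{H}om(\widetilde\VV,\VV).
\end{equation}
All these sheaves are reflexive, and over the free locus they all equal $\End(\mathcal S^W)$. So we need only check at $D_{H,i}$, where we may replace $W$ by $W_H$. Any two $W_H$-invariant lifts of our idempotent are conjugate by an invariant unit, so we may again suppress $V^H$.

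Put $u=x^p$ and $v=y^p$. Then $\mathcal S$ has a basis $b_k=x^kb_0$ for $0\leq k<p$, with $b_0$ invariant and $wb_k=(k+\varepsilon)b_k$. Here $\varepsilon^p-\varepsilon=uv$, and $\varepsilon$ is a unit times $uv$. With $\NN_k$ now formed from $u$ and $v$,
$$\VV=\bigoplus_k\NN_{-k}\,b_k\qquad\text{and}\qquad\widetilde\VV=\bigoplus_k\NN_k^{-1}\,b_k.$$
Up to units, $tb_k=b_{k+\ell}$ for $k+\ell<p$, and
$$tb_{p-r}=\begin{cases}u\,b_{\ell-r}&\text{if }1\leq r\leq i,\\ v^{-1}b_{\ell-r}&\text{if }i<r\leq\ell.\end{cases}$$
At the generic point of $C_i$ we have $u\NN_{r-1}=\NN_r$ in the first case and $v^{-1}\NN_{r-1}=\NN_r$ in the second. So $t\VV=\VV$ and $\DD_i\subseteq\End(\VV)$. Equality holds because an Azumaya algebra is a maximal order. At the same point $\NN_k\NN_{-k}=(uv)^{\nu(k)}$, and $f$ multiplies $b_k$ by a unit times $(uv)^{\nu(k)}$. Hence $f\widetilde\VV=\VV$ and $\DD_if=\Hom(\widetilde\VV,\VV)$. This proves \eqref{splitting}.

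For $p>N$ the module $\Sigma$ contains every irreducible representation of $W$. So by \eqref{splitting}, each $W\times W$-multiplicity sheaf of the Frobenius twist of $\mathcal E$ or $\BB$ is a summand of $\DD$ or $\MM$. The theorem follows over the completion at the origin, and then everywhere by equivariance. \qed

\section{Proofs of Theorems \ref{main} and \ref{main2}}

\subsection{Proof of Theorem \ref{main2}} We return to $\CC$. Let $S\rtimes W$ act on $\BB$ through the second tensor factor, and form the Koszul complex
$$\mathcal K_\bullet=(\BB\otimes\Lambda^\bullet V^*)^W.$$
By \eqref{sections} its global sections are the complex $(\Omega^\bullet_W,\iota)$. Its terms have no higher cohomology by Theorem \ref{square}. So it suffices to show that $\mathcal K_\bullet$ has no homology in positive degrees. For a homogeneous invariant $a$ of positive degree, multiplication by $da$ gives a null-homotopy of a non-zero multiple of $a$. So the homology is supported on $\pi^{-1}(0)$.

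Complete at a closed point of $\pi^{-1}(0)$, and let $a_1,\dots,a_{2n}$ be a system of parameters there. By Theorem \ref{square}, the completed stalk $\widehat\BB$ is free of finite rank over $\CC[[a]]=\CC[[a_1,\dots,a_{2n}]]$. Its fiber $F=\widehat\BB/(a_1,\dots,a_{2n})$ affords a multiple of the regular representation, because its generic fiber does. Choose a chart $X_\varphi$ containing our point. The map $\varphi$ is invertible on $\PP\otimes\PP$ over $U\cap X_\varphi$, hence on $\BB$ over $X_\varphi$, hence on $F$. So $F$ is semistable.

By Theorem \ref{vanishing}, the completion of $\mathcal K_\bullet$ is homotopy equivalent to a complex of finite free $\CC[[a]]$-modules in degrees $0,\dots,n$. By Lemma \ref{moduli}, its homology is supported in codimension at least $n$. Suppose there were homology in positive degree, and localize at a minimal prime of its support. We obtain a complex of free modules of length at most $n$, over a regular local ring of dimension at least $n$, whose positive homology is non-zero and of finite length. This contradicts the acyclicity lemma of Peskine and Szpiro. \qed

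\subsection{Half of the Koszul complex} It remains to compute an Euler characteristic. For an irreducible $W$-module $E$, placed in degree zero, let $M(E)$ be the subcomplex $S_{\Lambda^\bullet\hh\otimes E}$ of the Koszul complex of $y_1,\dots,y_n$ on $S\otimes E$. Its homology is killed by $\CC[y]^W_+$, so is finitely generated over $\CC[x]$. Thus for the Euler grading
$$\sum_q(-1)^q\,\mathrm{Hilb}\,H_q(M(E))=\frac{P_E(t)}{(1-t)^n}$$
for a Laurent polynomial $P_E$.

\begin{lemma}\label{monomial}
The polynomial $P_E$ has at most one term.
\end{lemma}

\begin{proof}
Put $B=\Gamma(U,\PP\otimes\PP)$. Write $x_i,y_i$ for the operators on the first factor and $x_i',y_i'$ for those on the second, and let $W$ act on the second. Let $C$ be the Koszul complex of the $x_i$ on the complex $M(E)=(B\otimes\Lambda^\bullet\hh\otimes E)^W$, whose differential is given by the $y_i'$. Then $P_E$ is the graded Euler characteristic of $C$. It is unchanged by a general reduction as in \ref{reduction}. So it is enough to show, over $\FF$, that all its exponents are congruent modulo $p$.

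We first deform $B$. The $\hbar$-adic completions of $\DD$ and $\cQ$ on $U$ deform $\OO_U$ and $\PP$, the latter as a locally free right $\DD$-module. By Theorem \ref{square}, and since $X\setminus U$ has codimension at least $4$, the bundles $\mathcal{E}nd(\PP)$ and $\PP\otimes\PP$ have no $H^1$ or $H^2$ on $U$. So $\PP$ also deforms, compatibly with the bigrading, to a locally free \emph{left} $\DD$-module $\cR$. For the same reason, the homogeneous endomorphisms of $\cR$ span a flat deformation $H'$ of $\End(\PP)=\End_{S^W}(S)=S\rtimes W$, and the homogeneous sections of $\cQ\otimes_\DD\cR$ span a flat deformation $B_\hbar$ of $B$. The algebras $\WA$ and $H'$ act on $B_\hbar$ and commute.

As $\hbar$ has bidegree $(1,1)$, the group $W$ and the elements $x_i',y_i'$ lift uniquely to $H'$, and the $y_i'$ still commute. So $C$ deforms to a complex $C_\hbar$.

Write $\deg$ for the Euler degree operator. The element $\eu=\sum x_iy_i\in\WA^W$ satisfies $[\eu,\cdot\,]=\hbar\deg$ on $\DD$ and $\cQ$. Hence $\eu'=\eu-\hbar\deg$ is a $\DD$-linear endomorphism of $\cR$, and
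$$\eu-\eu'=\hbar\deg\quad\text{on }B_\hbar.$$
The element $\eu'\in H'$ has bidegree $(1,1)$, commutes with $W$, and reduces to $\sum y_i'x_i'$. So $\eu'=\sum y_i'x_i'+\hbar z$ with $z$ central in $\FF W$. Moreover $[\eu',y_i']=\hbar y_i'$.

Let $q$ and $q'$ be the Koszul degrees for the $x_i$ and the $y_i'$. The Euler degree on $C_\hbar$ is $\deg+q-q'$. The usual homotopy formed from the $y_i$ shows that $\eu+\hbar q$ is null-homotopic.

Next, $(H'\otimes\Lambda^\bullet\hh\otimes E)^W$ is a projective resolution of the right $H'$-module $((H'/\sum y_i'H')\otimes E)^W$. Left multiplication by $\eu'+\hbar q'$ is an endomorphism of this resolution. On the generating subspace $(\FF W\otimes E)^W$ of the module it acts as $\hbar z$, which is a scalar $\hbar z_E$. So $\eu'+\hbar q'$ is homotopic to $\hbar z_E$, on the resolution and hence on $C_\hbar$.

Subtracting, $\hbar(\deg+q-q'+z_E)$ is null-homotopic on $C_\hbar$. So in each Euler degree not congruent to $-z_E$, the homology of $C_\hbar$ is $\hbar$-torsion. It is also finitely generated over $\FF[\hbar]$, by the graded Nakayama lemma. In such a degree the Euler characteristic of $C=C_\hbar/\hbar$ is zero.
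\end{proof}

\begin{lemma}\label{exterior}
For $E=\Lambda^k\hh^*$ we have $P_E(t)=\binom nk t^{kg-N}$.
\end{lemma}

\begin{proof}
The module $E$ is irreducible by Steinberg's theorem. After inverting all the $x_H$, the complex $M(E)$ becomes the ordinary Koszul resolution of $\CC[x]\otimes E$. So $P_E(1)=\binom nk$, and by Lemma \ref{monomial} it remains to find $P_E'(1)$.

This number is the degree of a generator of the determinant of $M(E)$ over $\CC[x]$. In the trivialization just given, the generator is $\prod_Hx_H^{m_H}$ for certain integers $m_H$, so $P_E'(1)=\sum_H m_H$. Inverting the $x_{H'}$ with $H'\neq H$ removes all the conditions defining $M(E)$ except the one at $H$. So $m_H$ may be computed with $W_H$ in place of $W$, and then in rank one.

Write $\ell=n_H$ and $I_r=(x^r,y^{\ell-r})\subseteq\CC[x,y]$ for $0\leq r\leq\ell$. For $0\leq r<\ell$, a line of $E$ whose product with $x^r$ is invariant contributes the injection $y:I_{r+1}\to I_r$. Its cokernel has as basis the $x^a$ with $a\geq r$ and the $x^ry^b$ with $0<b<\ell-r$. Its Hilbert series is $t^{2r+1-\ell}/(1-t)$, so the line contributes $2r+1-\ell$ to $m_H$.

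In $\Lambda^k\hh^*$ there are $\binom{n-1}{k-1}$ lines with $r=\ell-1$ and $\binom{n-1}{k}$ with $r=0$. As $\sum_H(n_H-1)=N$, we get
$$P_E'(1)=N\left(\binom{n-1}{k-1}-\binom{n-1}k\right)=\binom nk(kg-N).\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{main}} Filter $\Omega^\bullet_W$ by the number $k$ of factors $dx_i$. The $k$th graded piece is $M(\Lambda^k\hh^*)$, shifted by $k$ in both homological and Euler degree. By Theorem \ref{main2} and Lemma \ref{exterior},
$$\mathrm{Hilb}(S/J_W)=\frac1{(1-t)^n}\sum_{k=0}^n(-1)^k\binom nk t^{k(g+1)-N}=t^{-N}\left(\frac{1-t^{g+1}}{1-t}\right)^n.$$
Setting $t=1$ gives the dimension. \qed

Corollary \ref{excess} follows, since $\iota$ identifies $\Omega^1_W/\iota(\Omega^2_W)$ with $J_W$ and carries $S\cdot(\Omega^1)^W$ onto $I_W$.

\subsection{The symmetric group}\label{Sn} We finish by checking that $\Omega^1_W=S\cdot(\Omega^1)^W$ for $W=S_n$. By pulling back to $\CC^n\oplus\CC^n$ and then restricting, we may use the permutation representation. By \eqref{concrete}, a form $\sum a_i\,dx_i+b_i\,dy_i$ lies in $\Omega^1_W$ when $a_i-a_k$ and $b_i-b_k$ belong to $(x_i-x_k,y_i-y_k)$ for all $i,k$.

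For a polynomial $G(u,v)$ with coefficients in $S$, the form $\sum_kG(x_k,y_k)\,dx_k$ is an $S$-linear combination of invariant forms. Suppose $a_1=\cdots=a_{i-1}=0$. Then
$$a_i\in\bigcap_{k<i}(x_i-x_k,y_i-y_k)=\prod_{k<i}(x_i-x_k,y_i-y_k),$$
since these ideals involve independent linear forms. So $a_i=G(x_i,y_i)$ for some $G\in\prod_{k<i}(u-x_k,v-y_k)$, and subtracting the corresponding form makes $a_1=\cdots=a_i=0$. By induction we remove all the $a_i$, and likewise all the $b_i$.

Thus $J_W=I_W$. The group $S_n$ has rank $n-1$ and $g=n$, so Theorem \ref{main} gives $\dim R_{S_n}=(n+1)^{n-1}$.

\end{document}
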